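\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A geodesic Lipschitz differentiability space with no Poincar\'e tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a geodesic metric on $[0,1]^4$ for which Lebesgue measure is doubling and Rademacher's theorem holds in the sense of Cheeger, although almost every rectifiable curve stays in one of a family of parallel hyperplanes. The space is purely PI unrectifiable, and none of its tangents, at any point, supports a Poincar\'e inequality for any doubling measure. Thus Cheeger's theorem has no converse for geodesic spaces, and none at the level of tangents.

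Variants on cubes of higher dimension are Ahlfors regular and differentiate Lipschitz maps into any prescribed superreflexive Banach space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Cheeger \cite{Che99} extended Rademacher's theorem to \emph{PI spaces}, that is, complete doubling spaces with a Poincar\'e inequality. Spaces on which his conclusion holds are called \emph{Lipschitz differentiability spaces} (LDS). A central problem in their theory is how much of the hypothesis can be recovered from the conclusion; see \cite{Hei07} and \cite[Question 1.17]{CKS16}. The expected answer was that every LDS is \emph{PI rectifiable}, i.e.\ made of countably many positive measure pieces of PI spaces. In particular its tangents would be PI spaces almost everywhere.

Several results point in this direction. An LDS carries rich families of curve fragments \cite{Bat15}. Its tangents at typical points contain many lines \cite{Dav15,CKS16} and are again LDS \cite{Sch16a}. If Lipschitz maps into all Banach spaces with the Radon--Nikod\'ym property (RNP) are differentiable, as they are on PI spaces \cite{CK09}, then the expected answer is correct, by Bate--Li \cite{BL18} and Eriksson-Bique \cite{EB19}. Recently Cakovi\'c and Soultanis \cite{CS26} constructed tangents of maps into arbitrary Banach spaces and proved Preiss's phenomenon for them, with a view to differentiability in infinite dimensions. A blow-up analysis then showed that an LDS inside an RNP space is rectifiable \cite{CEBS26}.

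In general the expected answer is wrong. Schioppa \cite{Sch16b} found a purely PI unrectifiable LDS, and Bate and Wald \cite{BW25} found a family of them. These examples have a common origin. Each arises from a PI space by contracting the distance between selected pairs of points, in the manner of \cite{LLR17}. For Schioppa's space this was observed in \cite{BW25}: its length metric satisfies a Poincar\'e inequality. The examples therefore leave room for three weaker converses to Cheeger's theorem.
\begin{itemize}
\item[(Q1)] Is every \emph{geodesic} doubling LDS PI rectifiable?
\item[(Q2)] Is every geodesic doubling LDS at least a nonsingular Lipschitz image of a PI space?
\item[(Q3)] Does an LDS have, at almost every point, \emph{some} tangent which is PI, or PI rectifiable?
\end{itemize}
In this article we answer all three questions negatively with one explicit space. To our knowledge it is the first LDS with no PI space behind it in any of these senses.

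\subsection{A geodesic differentiability space}
Fix $n\ge3$ and the alphabet $\cA=\{0,1\}^n$. Let $\tau_0(s)=s/2$ and $\tau_1(s)=1-s/2$. For $a\in\cA$, let $\tau_a:[0,1]^n\to[0,1]^n$ act by $\tau_{a_j}$ in the $j$th coordinate, and let $p_a$ be its fixed point. For a finite word $w=w_1\dots w_N$ in $\cA$ and a letter $e\in\cA$, set
\[
\tau_w=\tau_{w_1}\circ\dots\circ\tau_{w_N},\qquad g_e(w)=\tau_w(p_e),\qquad k_e(w)=\#\{j:\ w_j\ne e\}.
\]
We call the points $g_e(w)$ \emph{gates}. They form a countable dense set.

\begin{definition}\label{def:X}
Let $\varnothing\ne E\subset\cA$ and let $X=[0,1]^n\times[0,1]^E$, with points $x=(t,z)$ and Lebesgue measure $\mu$. Two kinds of line segments in $X$ are \emph{admissible}.
\begin{itemize}
\item[(h)] A segment on which $z$ is constant. Its cost is its length.
\item[(v)] A segment on which $t=g_e(w)$ for some $e\in E$ and some word $w$, and only $z_e$ varies. Its cost is $2^{k_e(w)}$ times its length.
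\end{itemize}
The distance $d(x,x')$ is the infimum of the total costs of finite chains of admissible segments from $x$ to $x'$.
\end{definition}

This is a metric of Grushin type (cf.\ \cite{FL83}) whose vertical coefficients vanish almost everywhere. The choice $n=3$, $\#E=1$ gives a metric on $[0,1]^4$. The terminology below is recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
The space $(X,d,\mu)$ has the following properties.
\begin{itemize}
\item[(i)] The metric $d$ is geodesic and induces the Euclidean topology, and $\mu$ is doubling. If $E=\cA$, then $\mu$ is Ahlfors regular of dimension $\alpha=n+2^{n+1}-1$.
\item[(ii)] $X$ is an LDS with the single chart $(t,z)\mapsto t$. More generally, every Lipschitz map from $X$ into a Banach space of martingale cotype $q<n$ is differentiable $\mu$-a.e.\ in this chart.
\item[(iii)] There is a $\mu$-null set $\Gamma$ such that $z$ is constant on every rectifiable curve which has zero length in $\Gamma$. No doubling measure makes $(X,d)$ a PI space. There is no Lipschitz map $F$ from a PI space $(Z,\nu)$ to $X$ with $F_*\nu\ll\mu$.
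\item[(iv)] $X$ is purely PI unrectifiable. If $E=\cA$, then every Lipschitz image in $X$ of a subset of an Ahlfors $\alpha$-regular PI space is $\mu$-null.
\end{itemize}
\end{theorem}

Part (ii) covers Hilbert targets for every $n\ge3$, and any given superreflexive target once $n$ is large. The exponent cannot be raised: for $p>n$ some Lipschitz map $X\to\ell^p$ is differentiable almost nowhere (Proposition \ref{prop:sharp}). By (iii), every bounded Borel function of $z$ has zero minimal weak upper gradient. Thus the slices $\{z=\mathrm{const}\}$ are completely decoupled for Newtonian Sobolev functions, while for Lipschitz functions they are coupled strongly enough to force differentiability.

The coupling works as follows. A Lipschitz function has small vertical oscillation over gates of low cost. If it oscillates noticeably over other points, then its component at the corresponding vertical frequency must vary in $t$, and this takes horizontal energy. Different frequencies are orthogonal and the total energy is finite, so almost every point sees such oscillation at only finitely many scales. The idea of summing energies over scales, and the relevance of dimension greater than two (or greater than $q$), come from \cite{Sch16b,BW25}. In those papers the different sheets are glued together, which forces the oscillation to vanish somewhere. Here nothing is glued, and a gate can only be compared with cheaper gates, which may be far away. The main new step is a Hardy inequality (Proposition \ref{prop:hardy}), obtained by matching dyadic cubes with cheaper ones by means of the cycle lemma of Dvoretzky and Motzkin \cite{DM47}.

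\subsection{Tangents}
A \emph{weak tangent} of $X$ is a pointed measured Gromov--Hausdorff (pmGH) limit of
\begin{equation}\label{eq:weak-tan}
\Big(X,\ \frac d{r_i},\ \frac{\mu}{\mu(B(x_i,r_i))},\ x_i\Big),\qquad x_i\in X,\quad r_i\to0.
\end{equation}
Up to a constant factor in the measure, this includes all tangents in the sense of \cite{CS26}, at all points, as well as their iterated tangents. Preiss's phenomenon is often used to pass from a given tangent to a better one. In $X$ no better one exists.

\begin{theorem}\label{thm:tan}
Let $(Y,d_Y,\mu_Y)$ be a weak tangent of $X$.
\begin{itemize}
\item[(i)] $Y$ is a geodesic doubling LDS, and Lipschitz maps from $Y$ into Banach spaces of martingale cotype $q<n$ are differentiable $\mu_Y$-a.e.
\item[(ii)] $Y$ is purely PI unrectifiable, and no doubling measure makes $(Y,d_Y)$ a PI space.
\end{itemize}
\end{theorem}

This is in sharp contrast with the RNP case, where tangents at almost every point are PI spaces \cite{EB19}.

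\section{Preliminaries}\label{sec:prelim}

\subsection{Metric and measure theoretic notions}
\subsubsection*{Notation}
Balls are open. We write $\LIP(f)$ for the Lipschitz constant of $f$, and
\[
\Lip f(x)=\limsup_{y\to x}\frac{\|f(y)-f(x)\|}{d(x,y)}.
\]
The average of $u$ over a set $S$ is $u_S$. A cube $Q\subset\R^n$ has side length $\ell(Q)$ and volume $|Q|$. Unless stated otherwise, constants $C,c>0$ depend only on $n$, and in Section \ref{sec:diff} also on $q$ and the target space.

\subsubsection*{Porosity}
A set $S$ is \emph{porous} if for each $x\in S$ there are $\eta>0$ and $y_j\to x$, $y_j\neq x$, with $\dist(y_j,S)\ge\eta\, d(y_j,x)$. A doubling measure satisfies the Lebesgue differentiation theorem \cite[Section 3.4]{HKST15}, and at a density point $a$ of a set $A$ the doubling condition gives
\begin{equation}\label{eq:density}
\dist(y,A)=o(d(y,a))\qquad\text{as }y\to a.
\end{equation}
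Hence doubling measures vanish on porous sets. Moreover $\Lip u(a)=\Lip(u|_A)(a)$ at such a point, for every Lipschitz map $u$.

\subsubsection*{PI spaces}
A \emph{PI space} $(Z,\nu)$ is a complete metric space with a doubling measure, for which there are $C_Z,\lambda,p\ge1$ such that
\begin{equation}\label{eq:PI}
\frac1{\nu(B)}\int_B|u-u_B|\ud\nu\le C_Z\,r\Big(\frac1{\nu(\lambda B)}\int_{\lambda B}(\Lip u)^p\ud\nu\Big)^{1/p}
\end{equation}
for all balls $B=B(a,r)$ and all Lipschitz functions $u$. The usual formulation with upper gradients implies \eqref{eq:PI}. We call $(X,\mu)$ \emph{purely PI unrectifiable} if $F_*(\nu|_A)\perp\mu$ whenever $A$ is a Borel subset of a PI space $(Z,\nu)$ and $F:A\to X$ is a bi-Lipschitz embedding.

\subsection{Differentiability and Banach targets}
Let $\varphi:X\to\R^n$ be Lipschitz and let $V$ be a Banach space. A map $f:X\to V$ is \emph{differentiable} at $x$ with respect to $\varphi$ if there is a unique linear $D:\R^n\to V$ with $\Lip(f-D\circ\varphi)(x)=0$. A pair $(U,\varphi)$, with $U$ Borel, is a \emph{chart} if every real Lipschitz function is differentiable at almost every point of $U$. An LDS is a metric measure space covered, up to a null set, by countably many charts.

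The space $V$ has \emph{martingale cotype} $q\in[2,\infty)$ if
\begin{equation}\label{eq:cotype}
\sum_m\|M_{m+1}-M_m\|_{L^q(V)}^q\le C\sup_m\|M_m\|^q_{L^q(V)}
\end{equation}
for all $V$-valued martingales. For $\R$ and for Hilbert spaces this holds with $q=2$, by orthogonality. By Pisier's theorem \cite{Pis75}, $V$ has martingale cotype $q$ for some $q<\infty$ if and only if it is superreflexive. Such a space has the RNP, so Lipschitz maps $u:[0,1]^n\to V$ are differentiable a.e.\ \cite[Chapter 6]{BeL00}. We put $\|\nabla u\|=\sum_j\|\partial_ju\|$. Integration along segments gives, as in the scalar case,
\begin{equation}\label{eq:cube-PI}
\int_Q\|u-u_Q\|^q\le C\ell(Q)^q\int_Q\|\nabla u\|^q\qquad\text{for all cubes }Q\subset[0,1]^n.
\end{equation}

\subsection{Coding of dyadic cubes}
The map $w\mapsto Q_w:=\tau_w([0,1]^n)$ is a bijection from words of length $|w|=N$ onto the closed dyadic subcubes of $[0,1]^n$ of side $2^{-N}$. In each coordinate this is the Gray code, which has the following property.

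\begin{lemma}\label{lem:gray}
If $|w|=|w'|=N$ and $\dist(Q_w,Q_{w'})<2^{-N}$, then $|k_e(w)-k_e(w')|\le n$ for all $e\in\cA$.
\end{lemma}
\begin{proof}
The two cubes intersect. It suffices to show that, in dimension one, the words of two intersecting dyadic intervals of equal length differ in at most one place. If their first letters agree, we remove that letter and use induction. Otherwise the intervals meet at $\frac12=\tau_0(1)=\tau_1(1)$. The remaining letters of both words then code the interval containing $1$, so they agree.
\end{proof}

An infinite word $\omega$ is a \emph{code} of $t$ if $t\in Q_{\omega|N}$ for all $N$, where $\omega|N=\omega_1\dots\omega_N$. Every point has a code. If $t$ is interior to $Q_w$, then all its codes begin with $w$. Thus almost every $t$ has a unique code, whose letters are independent and uniformly distributed. The word $wee\dots$ is a code of $g_e(w)$. Having chosen a code $\omega$ of $t$, we write $k_e^N(t)=k_e(\omega|N)$. The statements below hold for every such choice.

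\section{Geometry of the space}\label{sec:geometry}

In this section we prove Theorem \ref{thm:main}(i) and show that $X$ is self-similar. For $x=(t,z)\in X$ and $N\ge0$, define the box
\[
R_N(x)=\big\{(t',z')\in X:\ \|t'-t\|_\infty\le2^{-N},\ \ |z_e'-z_e|\le2^{-N-k_e^N(t)}\text{ for all }e\in E\big\}.
\]

\begin{lemma}\label{lem:box}
If $x=(t,z)$, $x'=(t',z')$ and $d(x,x')<2^{-N}$, then
\begin{equation}\label{eq:z-lip}
|z_e-z_e'|\le2^{\,n-k_e^N(t)}\,d(x,x'),\qquad e\in E.
\end{equation}
Moreover $B(x,2^{-n-N})\subset R_N(x)\subset B(x,C2^{-N})$.
\end{lemma}
\begin{proof}
Let $\omega$ be the chosen code of $t$. Consider a chain from $x$ of cost less than $2^{-N}$, and one of its segments of type (v), lying over $g_e(w)$. Then $|g_e(w)-t|<2^{-N}$. Let $w'$ consist of the first $N$ letters of $wee\dots$, so that $g_e(w)\in Q_{w'}$. By Lemma \ref{lem:gray},
\[
k_e(w)\ge k_e(w')\ge k_e^N(t)-n.
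\]
This proves \eqref{eq:z-lip}, and the first inclusion follows.

To reach a point of $R_N(x)$ from $x$, visit the gates $g_e(\omega|N)\in Q_{\omega|N}$, $e\in E$, one after another. Adjust $z_e$ over the corresponding gate, at cost at most $2^{-N}$, and finally move to $t'$. The total cost is less than $C2^{-N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The distance $d$ dominates the Euclidean one, and the boxes are Euclidean neighbourhoods. By Lemma \ref{lem:box}, $d$ is a metric inducing the Euclidean topology. A chain is a path whose $d$-length is at most its cost. So $(X,d)$ is a compact length space, and hence geodesic.

The measure of $R_N(x)$ is comparable to
\begin{equation}\label{eq:volume}
2^{-nN}\prod_{e\in E}2^{-N-k_e^N(t)}.
\end{equation}
This quantity changes by a bounded factor when $N$ increases by one, so $\mu$ is doubling by Lemma \ref{lem:box}. If $E=\cA$, then $\sum_ek_e^N(t)=(2^n-1)N$ and \eqref{eq:volume} equals $2^{-\alpha N}$.
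\end{proof}

We record that $d$ is invariant under vertical translations:
\begin{equation}\label{eq:transl}
d\big((t,z),(t',z')\big)\ \text{ depends only on $t$, $t'$ and $z-z'$.}
\end{equation}
Indeed, in any chain we can shorten the segments in direction $z_e$ and give them all the same orientation, without changing their total displacement. The new chain costs no more and stays between $z$ and $z'$ in each coordinate, so it can be translated with its endpoints.

\subsubsection*{Tiles}
Let $|w|=N$, and for each $e\in E$ let $y_e\in[0,1)$ be a multiple of $2^{-N-k_e(w)}$. Define $\sigma:X\to X$ by
\[
\sigma(t,z)=\big(\tau_w(t),\ (y_e+2^{-N-k_e(w)}z_e)_{e\in E}\big).
\]
We call $S=\sigma(X)$ a \emph{tile of generation $N$}. These tiles cover $X$ and overlap in null sets. We have $\mu|_S=\mu(S)\,\sigma_*\mu$, and by \eqref{eq:volume} $\mu(S)$ is comparable to $\mu(B(x,2^{-N}))$ for $x\in S$.

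\begin{lemma}\label{lem:tile}
For all $x,x'\in X$ we have $c\,d(x,x')\le2^Nd(\sigma x,\sigma x')\le d(x,x')$.
\end{lemma}
\begin{proof}
We have $\tau_w(g_e(v))=g_e(wv)$ and $k_e(wv)=k_e(w)+k_e(v)$. So $\sigma$ maps admissible segments to admissible segments and multiplies costs by $2^{-N}$. This gives the upper bound.

If $\omega$ is a code of $t$, then $w\omega$ is a code of $\tau_w(t)$, and with these codes $\sigma^{-1}(R_{N+j}(\sigma x))=R_j(x)$ for $j\ge0$. By Lemma \ref{lem:box}, the inequality $2^Nd(\sigma x,\sigma x')<2^{-n-j}$ thus implies $d(x,x')<C2^{-j}$. Since $X$ has diameter at most $C$, the lower bound follows.
\end{proof}

\section{Differentiability of Lipschitz maps}\label{sec:diff}

In this section we prove Theorem \ref{thm:main}(ii). We fix a Banach space $V$ of martingale cotype $q\in[2,n)$. We also fix $e\in E$ and write $k=k_e$. For a dyadic cube $Q=Q_w$, set
\[
m(Q)=|w|+k(w),\qquad\text{and let}\qquad\cD_m=\{Q:\ m(Q)=m\}.
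\]
Thus $2^{-m(Q)}$ is the extent in direction $z_e$ of a tile over $Q$. The value of $m$ increases by $1$ or $2$ from a cube to its child. Hence the cubes in $\cD_m$ have disjoint interiors, and their words have length between $m/2$ and $m$.

\subsection{A Hardy inequality}
The main result of this subsection is the following estimate.

\begin{proposition}\label{prop:hardy}
There are $p\ge q$ and $C$ with the following property. Let $m\ge0$, and let $u:[0,1]^n\to V$ be a Lipschitz map with $\|u\|\le\ell(Q)$ on each $Q\in\cD_m$. Then
\[
\sum_{Q\in\cD_m}\int_Q\frac{\|u\|^p}{\ell(Q)^p}\le C\int_{[0,1]^n}\|\nabla u\|^q+C2^{-m}.
\]
\end{proposition}

We will compare each cube of $\cD_m$ with a smaller cube of $\cD_m$, on which the hypothesis is stronger. The two cubes may be far apart, but only when both belong to a set of codimension greater than $q$.

\subsubsection*{Thin words}
Let $D=2^n-1$. As $q<n$, we can choose $\theta\in(0,1)$ with $1+D\theta<2^{n-q}$, and then an integer $b\ge2$ and $\eta>0$ with
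\[
2^{-n}\theta^{-1/b}(1+D\theta)\le2^{-q-2\eta}.
\]
A word $v$ is \emph{thin} if $k(v)\le|v|/b+2$. Since $\sum_{|v|=r}\theta^{k(v)}=(1+D\theta)^r$, we have
\begin{equation}\label{eq:thin}
2^{-nr}\,\#\{v\text{ thin}:\ |v|=r\}\le\theta^{-2}\,2^{-(q+2\eta)r}.
\end{equation}

For a word $w$ and $0\le r\le|w|$, let $K_r(w)$ be the number of letters different from $e$ among the \emph{last} $r$ letters of $w$. Put
\[
S_r(w)=bK_r(w)-r.
\]
This is a walk which starts from $0$ and has steps $b-1$ and $-1$. For integers $i,h\ge1$, let $\cW(i,h)$ be the set of words $v$ of length $i$ such that $S_i(v)=h$ and $S_r(v)<h$ for all $r<i$. Every such word has $k(v)=(h+i)/b$.

\begin{lemma}\label{lem:count}
If $b<h<2b$, then $\#\cW(i,h)\le2b^2D\cdot\#\cW(i,h-b)$ for all $i$.
\end{lemma}

\begin{lemma}\label{lem:partner}
There is a constant $M$ such that, for each $m$, there are a family $\cD_m'\subset\cD_m$ and a map $Q\mapsto Q^*$ from $\cD_m'$ to $\cD_m$ with the following properties.
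\begin{itemize}
\item[(i)] The cubes of $\cD_m\setminus\cD_m'$ have total volume at most $C2^{-m}$.
\item[(ii)] The map is at most $M$-to-one, and $\ell(Q^*)=\ell(Q)/2$.
\item[(iii)] We can write $Q=Q_{w'v}$ and $Q^*=Q_{w'v^*}$, where all terminal segments of $v$ and of $v^*$ are thin.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We first recall the argument of the cycle lemma. Let $v$ be any word of length $i$ with $S_i(v)=h\ge1$. Extend its steps periodically to obtain a walk $(S_r)_{r\in\mathbb Z}$ with $S_{r+i}=S_r+h$. Call $j$ a \emph{record} if $S_r<S_j$ for all $r<j$. It is enough to check this for $j-i\le r<j$. Hence the cyclic shifts of $v$ which lie in $\cW(i,h)$ correspond to the records in one period.

Records exist, since $S_r\to\pm\infty$ as $r\to\pm\infty$. If $j$ is a record, then so is $j+i$, and the records in $[j,j+i)$ have distinct integer values in $[S_j,S_j+h)$. So between $1$ and $h$ of the $i$ cyclic shifts of $v$ lie in $\cW(i,h)$. With $K=(h+i)/b$, double counting gives
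\[
\frac1i\binom iKD^K\le\#\cW(i,h)\le\frac hi\binom iKD^K
\]
whenever $K$ is an integer.

Now let $b<h<2b$. We may assume that $\cW(i,h)\ne\varnothing$, so that $K$ is an integer with $i/b<K\le i$. Replacing $h$ by $h-b$ replaces $K$ by $K-1$. Therefore
\[
\frac{\#\cW(i,h)}{\#\cW(i,h-b)}\le hD\,\frac{i-K+1}{K}\le2b^2D.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:partner}]
By Lemma \ref{lem:count}, for all $i$ and $b<h<2b$ we can fix a map $\pi:\cW(i,h)\to\cW(i,h-b)$ which is at most $2b^2D$-to-one. Note that $k(\pi(v))=k(v)-1$.

Let $\cD_m'$ consist of the cubes $Q_w\in\cD_m$ for which $S_r(w)>b$ for some $r\le|w|$. The remaining cubes of $\cD_m$ have thin words of length at least $m/2$. Since $q\ge2$, (i) follows from \eqref{eq:thin}.

For $Q=Q_w\in\cD_m'$, let $i$ be the first time with $S_i(w)>b$, and put $h=S_i(w)$. Then $b<h<2b$ and $w=w'v$ with $v\in\cW(i,h)$. Define
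\[
v^*=\pi(v)\,e,\qquad Q^*=Q_{w'v^*}.
\]
Compared with $w$, the word $w'v^*$ is one letter longer and has one letter fewer that differs from $e$. Thus $Q^*\in\cD_m$ and $\ell(Q^*)=\ell(Q)/2$. We have $S_r(v)<2b$ and $S_r(\pi(v))<b$ for all $r\le i$, which gives (iii).

It remains to bound the multiplicity. The cube $Q^*$ determines the word $w'\pi(v)$. At time $i$, the walk of this word exceeds all its earlier values and lies in $\{1,\dots,b-1\}$. There are fewer than $b$ such times. Each of them determines $w'$, $\pi(v)$ and $h$, and leaves at most $2b^2D$ choices for $v$. So (ii) holds with $M=2b^3D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hardy}]
Put
\[
a(Q)=\frac{\|u_Q\|}{\ell(Q)}\le1\quad(Q\in\cD_m),\qquad
\delta(Q)=\frac{\|u_Q-u_{Q^*}\|}{\ell(Q)}\le2\quad(Q\in\cD_m').
\]

\textsc{Step 1.} We claim that
\begin{equation}\label{eq:delta}
\sum_{Q\in\cD_m'}|Q|\,\delta(Q)^q\le C\int\|\nabla u\|^q.
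\end{equation}
For a dyadic cube $R$, let $G(R)^q=|R|^{-1}\int_R\|\nabla u\|^q$. By \eqref{eq:cube-PI}, $\|u_{R'}-u_R\|\le C\ell(R)G(R)$ for each child $R'$ of $R$. For $Q=Q_w\in\cD_m$, define
\[
H(Q)=\sum_{\substack{w=w'v\\ v\text{ thin}}}2^{(q+\eta)|v|}\,G(Q_{w'})^q.
\]
Join $Q$ to $Q^*$ through their common ancestor from Lemma \ref{lem:partner}(iii), and sum the differences of consecutive averages. An ancestor $R$ lying $r$ generations above $Q$ or $Q^*$ contributes at most $C2^rG(R)$ to $\delta(Q)$, and the $r$ intervening letters form a thin word. H\"older's inequality gives
\[
\delta(Q)^q\le C\big(H(Q)+H(Q^*)\big).
\]
By Lemma \ref{lem:partner}(ii), the left side of \eqref{eq:delta} is thus at most $C\sum_{Q\in\cD_m}|Q|H(Q)$.

Fix $R=Q_{w'}$. If $Q_{w'v}\in\cD_m$, then $0\le m-m(R)\le2|v|$. By \eqref{eq:thin},
\[
\sum_{\substack{v\text{ thin}\\ Q_{w'v}\in\cD_m}}|Q_{w'v}|\,2^{(q+\eta)|v|}
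\le C|R|\sum_{r\ge(m-m(R))/2}2^{-\eta r}\le C|R|\,2^{-\eta(m-m(R))/2}.
\]
Consequently
\[
\sum_{Q\in\cD_m}|Q|H(Q)\le C\sum_{j=0}^m2^{-\eta(m-j)/2}\sum_{R\in\cD_j}\int_R\|\nabla u\|^q\le C\int\|\nabla u\|^q,
\]
because the cubes of each $\cD_j$ have disjoint interiors. This proves \eqref{eq:delta}.

\textsc{Step 2.} Choose $p\ge q$ with $(3/4)^p\,2^nM\le1/2$. For $Q\in\cD_m'$ we have
\[
a(Q)\le\tfrac12a(Q^*)+\delta(Q)\le\max\big\{\tfrac34a(Q^*),\,3\delta(Q)\big\},
\]
and hence $a(Q)^p\le(3/4)^pa(Q^*)^p+C\delta(Q)^q$. Multiply by $|Q|=2^n|Q^*|$ and sum. Lemma \ref{lem:partner}(i)--(ii) and \eqref{eq:delta} give
\[
\sum_{Q\in\cD_m}|Q|a(Q)^p\le\frac12\sum_{Q\in\cD_m}|Q|a(Q)^p+C\int\|\nabla u\|^q+C2^{-m}.
\]
The sum is finite, so the first term on the right can be absorbed. Finally, $\|u-u_Q\|\le2\ell(Q)$ on $Q\in\cD_m$, so \eqref{eq:cube-PI} yields
\[
\int_Q\frac{\|u\|^p}{\ell(Q)^p}\le C|Q|a(Q)^p+C\int_Q\frac{\|u-u_Q\|^q}{\ell(Q)^q}\le C|Q|a(Q)^p+C\int_Q\|\nabla u\|^q.
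\]
Summing over $Q\in\cD_m$ completes the proof.
\end{proof}

\subsection{Vertical oscillation and differentiability}
Let $f:X\to V$ be $1$-Lipschitz. Denote by $O_N(x)$ the supremum of $\|f(x')-f(x)\|$ over the points $x'\in R_N(x)$ which differ from $x$ only in the coordinate $z_e$.

\begin{lemma}\label{lem:vertical}
For $\mu$-a.e.\ $x\in X$ we have $2^NO_N(x)\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Suppose that $t\in Q\in\cD_m$, and that $x=(t,z)$ and $x'$ differ only in $z_e$, by at most $2^{-m-J}$, where $J\ge0$. Then
\begin{equation}\label{eq:vert-dist}
d(x,x')\le C2^{-J/2}\ell(Q).
\end{equation}
Indeed, a dyadic cube $Q'$ with $t\in Q'\subset Q$ and lying $\lfloor J/2\rfloor$ generations below $Q$ has $m(Q')\le m+J$, and Lemma \ref{lem:box} applies.

Let $A_mf(t,z)$ be the average of $f$ in the variable $z_e$ over the half-open dyadic interval of length $2^{-m}$ containing $z_e$. Fix $J\ge1$ and put $u_m=A_{m+J}f-A_mf$. The map $f$ is $1$-Lipschitz in $t$, and $\partial_{t_j}A_mf=A_m\partial_{t_j}f$ is a bounded martingale in $m$. By \eqref{eq:cotype} and the triangle inequality,
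\[
\sum_m\int_X\|\nabla_tu_m\|^q\ud\mu<\infty.
\]
By \eqref{eq:vert-dist}, $\|u_m(\cdot,z)\|\le C\ell(Q)$ on every $Q\in\cD_m$. We apply Proposition \ref{prop:hardy} to $C^{-1}u_m(\cdot,z)$, integrate in $z$ and sum over $m$ to obtain
\begin{equation}\label{eq:sum}
\sum_m\sum_{Q\in\cD_m}\int_{Q\times[0,1]^E}\frac{\|u_m\|^p}{\ell(Q)^p}\ud\mu<\infty.
\end{equation}

Let $u_m^*(x)$ be the supremum of $\|u_m(x')\|$ over the points $x'$ which differ from $x$ only in $z_e$, by at most $2^{1-m}$. As a function of $z_e$, $u_m$ is constant on dyadic intervals of length $2^{-m-J}$. Hence
\[
\int_0^1(u_m^*)^p\ud z_e\le5\cdot2^J\int_0^1\|u_m\|^p\ud z_e,
\]
and \eqref{eq:sum} also holds with $u_m^*$ in place of $\|u_m\|$. For almost every $x=(t,z)$ we conclude that
\[
2^Nu^*_{m_N}(x)\to0,\qquad\text{where }m_N=N+k_e^N(t).
\]

Fix such an $x$, let $m=m_N$, and consider $f$ on the line through $x$ in direction $z_e$. Let $I$ be the dyadic interval of length $2^{-m}$ containing $z_e$, or one of its two neighbours. On $I$ the function $A_mf$ is constant, and by \eqref{eq:vert-dist}
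\[
\|f-A_mf\|\le\|u_m\|+\|f-A_{m+J}f\|\le u_m^*(x)+C2^{-N-J/2}.
\]
Since $f$ is continuous, its oscillation on the closure of $I$ is at most twice this bound. Thus $O_N(x)\le6u_m^*(x)+C2^{-N-J/2}$, and $\limsup_N2^NO_N(x)\le C2^{-J/2}$. As $J$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We may assume that $f:X\to V$ is $1$-Lipschitz. Apply Lemma \ref{lem:vertical} to each $e\in E$. By Egorov's theorem and Lemma \ref{lem:box}, there is a compact set $K$, with $\mu(X\setminus K)$ as small as we wish, such that
\begin{equation}\label{eq:egorov}
\|f(y')-f(y)\|=o(d(y,y'))\qquad\text{as }d(y,y')\to0,
\end{equation}
uniformly over $y\in K$ and points $y'$ differing from $y$ in a single $z$-coordinate.

Almost every $x=(t,z)\in K$ is a density point of $K$, has $z\in(0,1)^E$, and is such that $f(\cdot,z)$ has a Euclidean differential $D$ at $t$. Fix such an $x$, and let $x'=(t',z')\to x$ and $r=d(x,x')$. Put $x_0=(t',z)$. Since $|t'-t|\le r$,
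\[
f(x_0)-f(x)=D(t'-t)+o(r).
\]
Pass from $x_0$ to $x'$ by changing one $z$-coordinate at a time, and write the steps as $x_{j+1}=x_j+v_j$. By Lemma \ref{lem:box}, all $x_j$ lie within distance $Cr$ of $x$. By \eqref{eq:density} there are $y_j\in K$ with $d(x_j,y_j)=o(r)$. For small $r$ we have $y_j+v_j\in X$, and \eqref{eq:transl} gives $d(x_{j+1},y_j+v_j)=o(r)$. In particular $d(y_j,y_j+v_j)\le Cr$. Now \eqref{eq:egorov} gives
\[
\|f(x_{j+1})-f(x_j)\|\le\|f(y_j+v_j)-f(y_j)\|+o(r)=o(r).
\]
Hence $f(x')-f(x)=D(t'-t)+o(r)$. The map $D$ is unique because the slice through $x$ is isometric to the Euclidean cube.
\end{proof}

\subsection{Sharpness of the exponent}
A similar threshold occurs for the spaces in \cite[Theorem 1.1]{BW25}.

\begin{proposition}\label{prop:sharp}
For $n<p<\infty$ there is a Lipschitz map $f:X\to\ell^p$ which is differentiable $\mu$-almost nowhere with respect to $t$.
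\end{proposition}
\begin{proof}
Let $v_0$ be the word of $[\frac14,\frac12]^n$. Let $\psi:\R^n\to[0,1]$ be Lipschitz, equal to $1$ on $Q_{v_0}$ and to $0$ outside $(0,1)^n$. Put $L_j=\lceil n^{-1}\log_2j\rceil$, $N_1=1$ and $N_{j+1}=N_j+L_j+3$. For each $j\ge1$ and each word $w$ of length $N_j$ whose last letter is not $e$, define
\[
f_w(t,z)=2^{-N_j-L_j}\,\psi(\tau_w^{-1}t)\,\sin\big(2^{N_j+k(w)+L_j}z_e\big),
\]
and let $f=(f_w)_w$.

For fixed $j$, the functions $f_w$ vanish outside the disjoint interiors of the cubes $Q_w$. So $f$ is Lipschitz in $t$ with constant $C(\sum_j2^{-pL_j})^{1/p}<\infty$. If $f_w$ does not vanish over the gate $g_e(v)$, then $w$ is an initial segment of $vee\dots$. Since these words $w$ do not end in $e$, the numbers $k(w)\le k(v)$ are distinct. As $|\partial_{z_e}f_w|\le2^{k(w)}$, the map $f$ is $2^{k(v)+1}$-Lipschitz in $z_e$ over $g_e(v)$. It does not depend on the other $z$-coordinates. Hence $f$ is Lipschitz on $(X,d)$.

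Consider the event that the $N_j$th letter of the code of $t$ is not $e$, and is followed by $v_0$ and then by $L_j$ copies of $e$. These events are independent and have probability at least $c/j$. So for almost every $t$ infinitely many of them occur. Suppose that the $j$th one does. Let $w$ be the first $N_j$ letters of the code, and put $N=N_j+L_j+2$. Then $\psi(\tau_w^{-1}t)=1$ and $k_e^N(t)\le k(w)+2$. Thus, for $x=(t,z)$, the argument of the sine in $f_w$ covers an interval of length at least $2^{-4}$ on $R_N(x)$. We find $x'=(t,z')\in R_N(x)$ with $\|f(x')-f(x)\|\ge c2^{-N}$, while $d(x,x')\le C2^{-N}$. As this happens for infinitely many $N$, the map $f$ is not differentiable at $x$.
\end{proof}

\section{Poincar\'e inequalities and tangents}\label{sec:tangents}

\subsection{Maps from PI spaces}
Let $\Gamma$ be the set of points $(t,z)\in X$ such that $t=g_e(w)$ for some $e\in E$ and some word $w$.

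\begin{lemma}\label{lem:Gamma}
The set $\Gamma$ is a countable union of porous sets, and $\Lip z_e=0$ on $X\setminus\Gamma$ for all $e\in E$.
\end{lemma}
\begin{proof}
Each fibre $\{t\}\times[0,1]^E$ is porous, since $(t',z)$ has distance $|t'-t|$ both from the fibre and from $(t,z)$. If $(t,z)\notin\Gamma$, then a code of $t$ is not eventually equal to $e$. So $k_e^N(t)\to\infty$, and \eqref{eq:z-lip} gives $\Lip z_e(t,z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $\gamma$ be a rectifiable curve, parametrized by arc length, with zero length in $\Gamma$. By Lemma \ref{lem:Gamma}, the Lipschitz function $z_e\circ\gamma$ has derivative zero a.e., so it is constant.

Every doubling measure on $X$ vanishes on $\Gamma$. Thus \eqref{eq:PI} fails for the nonconstant function $z_e$.

Finally, let $F$ be a Lipschitz map from a PI space $(Z,\nu)$ with $F_*\nu\ll\mu$. Then $\Lip(z_e\circ F)=0$ holds $\nu$-a.e., so $z_e\circ F$ is constant by \eqref{eq:PI}. Hence $F(Z)$ is $\mu$-null, a contradiction.
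\end{proof}

For maps defined only on a subset of a PI space we have the following substitute.

\begin{proposition}\label{prop:collapse}
Let $A$ be a bounded Borel subset of a PI space $(Z,\nu)$, and let $F:A\to X$ be Lipschitz with $F_*(\nu|_A)\ll\mu$. Then
\[
\lim_{r\to0}\frac{\nu(B(a,r))}{\mu(B(F(a),r))}=0\qquad\text{for $\nu$-a.e.\ }a\in A.
\]
\end{proposition}
\begin{proof}
Splitting $A$ according to the value at $F(a)$ of the density of $F_*(\nu|_A)$, we may assume that $F_*(\nu|_A)\le M\mu$ for some $M$. Let $L=\max\{1,\LIP(F)\}$, and let $\lambda,p$ be as in \eqref{eq:PI}. In this proof constants may depend on $L$ and $Z$.

Fix $e\in E$ and a density point $a$ of $A$, and write $F(a)=(t,z)$. For small $r$, let $B=B(a,r)$, and choose $N$ with $2^{-N-1}\le2\lambda Lr<2^{-N}$. By \eqref{eq:z-lip} and Lemma \ref{lem:gray}, the function
\[
u=2^{k_e^N(t)}\,z_e\circ F
\]
is $2^{2n}L$-Lipschitz on $A\cap\lambda B$. Extend it to $Z$ with the same constant. We have $\nu(F^{-1}(\Gamma))=0$. So Lemma \ref{lem:Gamma} and \eqref{eq:density} give $\Lip u=0$ at $\nu$-a.e.\ point of $A\cap\lambda B$. By \eqref{eq:PI},
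\[
\frac1{\nu(B)}\int_B|u-u_B|\ud\nu\le r\varepsilon(r),\qquad
\varepsilon(r):=C\Big(\frac{\nu(\lambda B\setminus A)}{\nu(\lambda B)}\Big)^{1/p}\to0.
\]
For small $r$, Chebyshev's inequality shows that the set $G=\{y\in A\cap B:\ |u(y)-u_B|\le4r\varepsilon(r)\}$ has $\nu(G)\ge\nu(B)/2$.

The image $F(G)$ lies in $B(F(a),2^{-N})$, and its $z_e$-coordinates lie in an interval of length $8r\varepsilon(r)2^{-k_e^N(t)}$. By \eqref{eq:z-lip} and \eqref{eq:volume}, $F(G)$ is contained in a Euclidean box of measure at most $C\varepsilon(r)\mu(B(F(a),r))$. Therefore
\[
\nu(B)\le2\nu(G)\le CM\varepsilon(r)\,\mu(B(F(a),r)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iv)]
Let $A$ be a Borel subset of a PI space $(Z,\nu)$, and let $F:A\to X$ be $L$-bi-Lipschitz. If $F_*(\nu|_A)$ is not singular to $\mu$, we can shrink $A$ so that it is bounded, $\nu(A)>0$ and $F_*(\nu|_A)=\rho\mu$. For $\nu$-a.e.\ $a\in A$, the point $F(a)$ is a Lebesgue point of $\rho$ with $\rho(F(a))>0$. For small $r$ we then have
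\[
\tfrac12\rho(F(a))\,\mu(B(F(a),r))\le\nu\big(F^{-1}(B(F(a),r))\big)\le\nu(B(a,Lr)).
\]
Since $\nu$ is doubling, this contradicts Proposition \ref{prop:collapse}.

Now let $E=\cA$, let $Z$ be Ahlfors $\alpha$-regular, and let $F:A\to X$ be Lipschitz. Extending $F$ to the closure of $A$ and exhausting, we may assume that $A$ is compact. Both $\mu$ and $\nu$ are comparable to $\mathcal H^\alpha$, so $\mu|_{F(A)}\le C'F_*(\nu|_A)$ for some $C'$. If $\mu(F(A))>0$, then $F_*(\nu|_A)$ is not singular to $\mu$, and Proposition \ref{prop:collapse} applies to a subset of $A$ of positive measure. This is impossible, because balls of radius $r$ have measure comparable to $r^\alpha$ in both spaces.
\end{proof}

\subsection{Weak tangents}
Theorem \ref{thm:tan} rests on the fact that every weak tangent is tiled by copies of $X$.

\begin{lemma}\label{lem:tiling}
Let $(Y,d_Y,\mu_Y)$ be a weak tangent of $X$. There are bi-Lipschitz embeddings $\sigma_j:X\to Y$ and constants $c_j>0$, $j\in\mathbb N$, such that
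\[
Y=\bigcup_j\sigma_j(X)\qquad\text{and}\qquad\mu_Y=\sum_jc_j\,\sigma_{j*}\mu.
\]
\end{lemma}
\begin{proof}
The spaces \eqref{eq:weak-tan} are uniformly doubling, so we can realize their convergence in a common proper metric space. Choose $N_i$ with $2^{-N_i}\le r_i<2^{1-N_i}$. List the tiles $S_{i,j}=\sigma_{i,j}(X)$ of generation $N_i$ in order of increasing distance from $x_i$. With $c_{i,j}=\mu(S_{i,j})/\mu(B(x_i,r_i))$ we have
\begin{equation}\label{eq:tiling}
\frac{\mu}{\mu(B(x_i,r_i))}=\sum_jc_{i,j}\,(\sigma_{i,j})_*\mu.
\end{equation}

The tiles have diameter at most $Cr_i$. By the doubling property, the number of those meeting $B(x_i,Rr_i)$ is bounded in terms of $R$. Conversely, $X$ is geodesic and has diameter at least $1$. So, for fixed $j$ and large $i$, the tile $S_{i,j}$ lies within distance $Cjr_i$ of $x_i$. In particular $c_{i,j}$ stays bounded away from $0$ and $\infty$ as $i\to\infty$.

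By Lemma \ref{lem:tile}, the maps $\sigma_{i,j}$ are uniformly bi-Lipschitz into the rescaled spaces. Using the Arzel\`a--Ascoli theorem and a diagonal argument, we pass to a subsequence along which, for every $j$, we have $c_{i,j}\to c_j>0$ and $\sigma_{i,j}\to\sigma_j$ uniformly. On each bounded set only boundedly many tiles occur. We may therefore pass to the limit both in $X=\bigcup_jS_{i,j}$ and in \eqref{eq:tiling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tan}]
The geodesic and doubling properties pass to pmGH limits. With the notation of Lemma \ref{lem:tiling}, write $\sigma_{j*}\mu=\rho_j\mu_Y$ and put $U_j=\sigma_j(X)\cap\{\rho_j>0\}$. These sets cover $\mu_Y$-almost all of $Y$, and $\mu_Y|_{U_j}\ll\sigma_{j*}\mu$.

Let $\varphi_j:Y\to\R^n$ be a Lipschitz extension of $t\circ\sigma_j^{-1}$. Let $f:Y\to V$ be Lipschitz, where $V$ has martingale cotype $q<n$. Theorem \ref{thm:main}(ii), applied to $f\circ\sigma_j$, shows that $f|_{\sigma_j(X)}$ is differentiable with respect to $\varphi_j$ at $\mu_Y$-a.e.\ point of $U_j$. At density points of $\sigma_j(X)$, \eqref{eq:density} shows that $f$ itself is then differentiable. This proves (i).

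Let $F$ be a bi-Lipschitz embedding of a Borel subset $A$ of a PI space $(Z,\nu)$ into $Y$, and suppose that $F_*(\nu|_A)$ is not singular to $\mu_Y$. After shrinking $A$ we have $\nu(A)>0$, $F(A)\subset U_j$ and $F_*(\nu|_A)\ll\sigma_{j*}\mu$ for some $j$. The map $\sigma_j^{-1}\circ F$ then contradicts Theorem \ref{thm:main}(iv). So $Y$ is purely PI unrectifiable.

Finally, let $\nu$ be any doubling measure on $Y$. By Baire's theorem, some $\sigma_j(X)$ contains a ball $B(y,r)$ of $Y$. Let $u$ be a Lipschitz extension of $z_e\circ\sigma_j^{-1}$ to $Y$, for some $e\in E$. By Lemma \ref{lem:Gamma}, $\Lip u=0$ on $B(y,r)\setminus\sigma_j(\Gamma)$, and $\sigma_j(\Gamma)$ is a countable union of porous sets, hence $\nu$-null. If \eqref{eq:PI} held, then $u$ would be constant on $B(y,r/\lambda)$. So $z_e$ would be constant on a nonempty open subset of $X$, which is absurd. This completes the proof.
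\end{proof}

\end{document}
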